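\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper,textwidth=145mm,textheight=220mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\frakH}{\mathfrak{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}

\title{Hausdorff groupoids and the $E$-theory of separable $C^{*}$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every separable $C^{*}$-algebra is shown to be $E$-equivalent to the reduced $C^{*}$-algebra of a twisted Hausdorff \'etale groupoid that is minimal and effective. If the algebra has a real form, no twist is needed. In particular, each second countable non-Hausdorff groupoid with a Haar system can be replaced by a Hausdorff \'etale one without changing its $E$-theory. The main tool is a strong convergence theorem for random monomial representations of free groups.
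\end{abstract}

\section{Introduction}

In \cite{timmermann}, Timmermann used the compactification of Fell \cite{fell} to turn a locally compact non-Hausdorff groupoid $G$ into a Hausdorff groupoid $\frakH G$. For \'etale $G$, Brix, Gonzales, Hume and Li \cite{bghl} showed that this cover detects nuclearity of $C^{*}_{r}(G)$ but can lose its $K$-theory. One may ask whether some other Hausdorff groupoid retains it and, more generally, which classes in bivariant $K$-theory are represented by reduced $C^{*}$-algebras of Hausdorff groupoids. For amenable \'etale groupoids, twisted or not, only the classes of commutative $C^{*}$-algebras occur \cite{tu,barlak}.

We show that without amenability, every class in $E$-theory occurs. Each separable $C^{*}$-algebra is $E$-equivalent to a simple, purely infinite $C^{*}$-algebra with a Cartan subalgebra, and the classes that occur without a twist are exactly those of the $C^{*}$-algebras with a real form (Theorem \ref{theorem:main}). For the proof, we encode the given algebra in the expectations of random monomial matrices. The individual matrices carry much unwanted information, but after a random lift, only their expectations survive in the limit (Theorem \ref{theorem:strong}). The last section compares the result with earlier work. First, we fix notation and collect the known facts that we use.

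\paragraph{Twisted groupoids}
All groupoids are second countable and locally compact, with Hausdorff unit space. A \emph{twisted groupoid} $(G,\Sigma)$ is a Hausdorff \'etale groupoid $G$ with a Fell line bundle $\Sigma$. The norm of $C^{*}_{r}(G,\Sigma)$ is the supremum of the norms in the regular representations on $\ell^{2}(G_{u})$, where $u$ runs through $G^{0}$ or through any dense subset of $G^{0}$.

A \emph{Cartan subalgebra} of a $C^{*}$-algebra $B$ is a maximal abelian subalgebra $D$ that contains an approximate unit of $B$, is the image of a faithful conditional expectation, and whose normalisers generate $B$. By Renault's theorem \cite{renault}, if $B$ is separable, then $(B,D)\cong(C^{*}_{r}(G,\Sigma),C_{0}(G^{0}))$ for a twisted groupoid with $G$ effective. Here $G$ is the groupoid of germs of the partial homeomorphisms induced by the normalisers.

A \emph{real form} of a $C^{*}$-algebra is the fixed point set of a conjugate-linear $*$-automorphism whose square is the identity.

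\paragraph{$E$-theory}
We write $A\sim B$ if the separable $C^{*}$-algebras $A$ and $B$ are isomorphic in the $E$-theory category of Connes and Higson \cite{connes}; see \cite[\S 25]{blackadar}. This holds if they are $KK$-equivalent, for example Morita equivalent. Cones and $\cO_{2}$-stable algebras are equivalent to $0$, and the double suspension of $A$ is equivalent to $A$. Moreover, $E$-theory is exact for all extensions $0\to I\to B\to B/I\to 0$. Thus $I\sim 0$ implies $B\sim B/I$, and $B/I\sim 0$ implies $B\sim I$.

\paragraph{Free groups and monomial matrices}
Let $F$ be the free group on a countable set $S$, with unit $e$, word length $\ell$ and left regular representation $\lambda$. The elements of $S\cup S^{-1}$ are called \emph{letters}. For $a\in\C F$, we denote by $|a|$ the pointwise absolute value. If $a$ is supported on words of length at most $q$, then Haagerup's inequality \cite{haagerup} gives $\|\lambda(|a^{m}|)\|\leq (mq+1)^{2}\|a^{m}\|_{2}\leq (mq+1)^{2}\|\lambda(a)\|^{m}$. Hence
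\begin{equation}\label{eq:haagerup}
 \limsup_{m}\|\lambda(|a^{m}|)\|^{1/m}\leq\|\lambda(a)\|.
\end{equation}

A unitary matrix is \emph{monomial} if each column has exactly one non-zero entry. We call a matrix \emph{admissible} if it is a convex combination of monomial unitaries. Admissible matrices are closed under convex combinations, direct sums and multiplication by scalars of modulus at most $1$. By Birkhoff's theorem, each doubly stochastic matrix is a convex combination of permutation matrices.

\section{Random monomial representations}

Let $T=(T_{s})_{s\in S}$ be a family of contractions on a Hilbert space $H$. Put $T_{s^{-1}}=T_{s}^{*}$ for $s\in S$, put $D_{s}=(1-T_{s}^{*}T_{s})^{1/2}$ for each letter $s$, and put $T_{x}=T_{x_{1}}\cdots T_{x_{l}}$ for each reduced word $x=x_{1}\cdots x_{l}$. For a letter $s$, define an operator $\pi_{T}(s)$ on $\ell^{2}(F)\otimes H$ by
\begin{align*}
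 \delta_{y}\otimes\xi&\mapsto\delta_{sy}\otimes\xi \qquad\text{if } y\neq e,s^{-1},\\
 \delta_{e}\otimes\xi&\mapsto\delta_{e}\otimes T_{s}\xi+\delta_{s}\otimes D_{s}\xi,\\
 \delta_{s^{-1}}\otimes\xi&\mapsto\delta_{e}\otimes D_{s^{-1}}\xi-\delta_{s}\otimes T_{s}^{*}\xi.
\end{align*}
The last two lines describe the Halmos dilation of $T_{s}$. So $\pi_{T}(s)$ is unitary with adjoint $\pi_{T}(s^{-1})$, and we obtain a representation $\pi_{T}$ of $F$. For scalar $T$, such deformations of $\lambda$ go back to Pytlik and Szwarc \cite{pytlik}, and the positive definite function $x\mapsto T_{x}$ is due to Bo\.zejko \cite{bozejko}. We regard operators on $\ell^{2}(F)\otimes H$ as $F\times F$-matrices.

\begin{lemma}\label{lemma:dilation}
\begin{enumerate}
\item For $a\in\C F$, the matrix $\pi_{T}(a)-\lambda(a)\otimes 1$ has finitely many non-zero entries. They lie in $C^{*}(1,T)$, and $\|\lambda(a)\|\leq\|\pi_{T}(a)\|$.
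\item The $(e,e)$-entry of $\pi_{T}(x)$ is $T_{x}$. If $x\neq e$ is cyclically reduced, then all other diagonal entries vanish.
\item Let $F'$ be generated by a subset of $S$, and let $L$ be a $\pi_{T}(F')$-invariant closed subspace orthogonal to $\delta_{e}\otimes H$. Then $\|\pi_{T}(a)|_{L}\|\leq\|\lambda(a)\|$ for all $a\in\C F'$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The first two claims hold for letters and pass to products. For the last one, translate finitely supported vectors on the right, far away from $e$.

2. Expand the $(y,y)$-entry of $\pi_{T}(x_{1})\cdots\pi_{T}(x_{l})$ as a sum over walks from $y$ to $y$, the letters being applied from right to left. Call a step \emph{outgoing} if its end point begins with the letter just applied. Any other step shortens the word or stays at $e$. As $x$ is reduced, each step after an outgoing one is outgoing and lengthens the word. So a walk from $e$ to $e$ never leaves $e$. A closed walk at $y\neq e$ must contain an outgoing step, and therefore $y$ begins with $x_{1}$. If $x$ is cyclically reduced, then $y$ does not begin with $x_{l}^{-1}$. But then every step lengthens the word, which is impossible.

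3. The group $F$ acts freely from the left on the edges $\{y,ys\}$ of its Cayley tree. Identify each $y\neq e$ with the first edge on the geodesic from $y$ to $e$. Then a letter $s$ acts by $y\mapsto sy$ for $y\neq s^{-1}$ and by $s^{-1}\mapsto s$. For $\xi\in L$, denote by $|\xi|$ the function $y\mapsto\|\xi(y)\|$ on the edges. For a letter $s\in F'$, the functions $|\pi_{T}(s)\xi|$ and $s|\xi|$ agree except possibly at $y=s$, and they have the same norm. So they are equal. Consequently, $\|\pi_{T}(a)|_{L}\|\leq\|\lambda(|a|)\|$. Apply this to the powers of $a^{*}a$ and use \eqref{eq:haagerup}.
\end{proof}

Assume now that $S$ has finitely many elements, say $r$, and that $T_{s}\in M_{n}(\C)$ is the mean of a finitely supported probability measure $\mu_{s}$ on the monomial unitaries. Given $M\in\mathbb{N}$, choose uniformly distributed permutations $w_{s}$ of $\{1,\dots,M\}$ and matrices $v_{s}(m)$ with law $\mu_{s}$, all independently. Define a random monomial representation $\rho_{M}$ of $F$ on $\C^{M}\otimes\C^{n}$ by
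\[
 \rho_{M}(s)(\delta_{m}\otimes\xi)=\delta_{w_{s}(m)}\otimes v_{s}(m)\xi \qquad (s\in S).
\]
We think of $v_{s}(m)$ as a weight on the edge from $m$ to $w_{s}(m)$ in the Schreier graph of the $w_{s}$.

\begin{theorem}\label{theorem:strong}
For each $a\in\C F$, the norms $\|\rho_{M}(a)\|$ converge to $\|\pi_{T}(a)\|$ in probability as $M\to\infty$. In particular, the limit depends only on the means of the measures $\mu_{s}$.
\end{theorem}

We use the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{cgtv} and need two lemmas. In both, $\|a\|$ denotes the norm in the full group $C^{*}$-algebra.

\begin{lemma}\label{lemma:expansion}
There are a linear functional $\nu$ on $\C F$ and a constant $C$ such that, for all $M,q\geq 1$ and all $a$ supported on words of length at most $q$,
\[
 |\nu(a)|\leq Cq^{4}\|a\|,\qquad
 \big|\Ex\Tr\rho_{M}(a)-Mn\,a(e)-\nu(a)\big|\leq Cq^{8}\|a\|/M.
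\]
Moreover, $\nu=\chi+\theta$, where $\chi(a)=\Tr(\pi_{T}(a)-\lambda(a)\otimes 1)$, where $|\theta(x)|\leq n\ell(x)$, and where $\theta(x)=0$ unless $x$ is a proper power.
\end{lemma}
\begin{proof}
Let $x\neq e$ be cyclically reduced of length at most $q$, and let $M\geq q$. Each fixed point of $x$ in $\{1,\dots,M\}$ gives a closed walk in the Schreier graph. Sort these walks by the isomorphism type $\Gamma$ of the pointed, $S$-labelled graph that they cover. If $\Gamma$ has $k$ vertices and $l_{s}$ edges with label $s$, then
\begin{equation}\label{eq:trace}
 \Ex\Tr\rho_{M}(x)=\sum_{\Gamma}c_{\Gamma}\,\frac{(M)_{k}}{\prod_{s}(M)_{l_{s}}}.
\end{equation}
Here $(M)_{k}$ is the falling factorial and $c_{\Gamma}$ is the expected trace of the product of the weights along the walk. It does not depend on $M$, and $|c_{\Gamma}|\leq n$.

All vertices of $\Gamma$ have degree at least $2$. So $l=\sum_{s}l_{s}$ satisfies $k\leq l\leq q$, and $k=l$ only if $\Gamma$ is a cycle. There is one such cycle for each $d$ such that $x$ is a $d$-th power. For $d=1$, each weight is used once and $c_{\Gamma}=\Tr T_{x}$. Hence \eqref{eq:trace} converges to a number $\nu(x)=\Tr T_{x}+\theta(x)$, where $\theta$ is as claimed. Extend $\nu$ and $\theta$ to class functions that vanish at $e$.

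By Lemma \ref{lemma:dilation}, $\chi$ is well defined and $\chi(x)=\Tr T_{x}$ for cyclically reduced $x\neq e$. It is a class function: writing $\pi=\pi_{T}$ and $\lambda$ for $\lambda\otimes 1$, we have
\[
 \chi(xy)=\Tr\big((\pi(x)-\lambda(x))\pi(y)\big)+\Tr\big(\lambda(x)(\pi(y)-\lambda(y))\big),
\]
and exchanging the two factors in each trace gives $\chi(yx)$. Thus $\nu=\chi+\theta$.

Put $z=1/M$. The fraction in \eqref{eq:trace}, divided by $M$, equals
\[
 z^{1+l-k}\prod_{j<k}(1-jz)\Big/\prod_{s}\prod_{j<l_{s}}(1-jz).
\]
Let $g(z)=\prod_{j<q}(1-jz)^{r}$ and $d_{0}=(r+1)q$. It follows that $M^{-1}\Ex\Tr\rho_{M}(a)=\psi(1/M)$ for $M\geq q$, where $\psi=f/g$ and $f$ is a polynomial of degree at most $d_{0}$. Also $\psi(0)=na(e)$ and $\psi'(0)=\nu(a)$.

On the interval $J=[0,1/(2d_{0}^{2})]$, we have $3/4\leq g\leq 1$. By Markov's inequality, each polynomial $h$ of degree at most $d_{0}$ satisfies $\|h'\|_{J}\leq 4d_{0}^{4}\|h\|_{J}$. Each point of $J$ is within $1/(8d_{0}^{4})$ of a point $1/M\in J$, and there $|f|\leq n\|a\|$. Therefore $\|f\|_{J}\leq n\|a\|+\|f\|_{J}/2$, that is, $\|f\|_{J}\leq 2n\|a\|$. Applying Markov's inequality twice to $f$ and to $g$, we get
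\[
 \|\psi'\|_{J}\leq Cq^{4}\|a\|,\qquad \|\psi''\|_{J}\leq Cq^{8}\|a\|,
\]
with $C$ depending only on $n$ and $r$. This gives the first estimate and, by Taylor's formula, the second one for $M\geq 2d_{0}^{2}$. For smaller $M$, the left hand side of the second estimate is at most $(2Mn+Cq^{4})\|a\|$, and it suffices to enlarge $C$.
\end{proof}

In the next proof, the splitting of a walk into five pieces is taken from \cite{cgtv}, and the reduction to non-negative coefficients from Magee and de la Salle \cite{magee}.

\begin{lemma}\label{lemma:growth}
$\limsup_{p}|\nu(a^{p})|^{1/p}\leq\|\pi_{T}(a)\|$ for each $a\in\C F$.
\end{lemma}
\begin{proof}
Put $R=\|\pi_{T}(a)\|\geq\|\lambda(a)\|$. A telescoping sum shows that $|\chi(a^{p})|$ is at most $pR^{p-1}$ times the trace norm of $\pi_{T}(a)-\lambda(a)\otimes 1$. It remains to treat $\theta$.

Let $\Pi$ be the set of proper powers different from $e$, and let $B_{q}\subseteq F$ be the ball of radius $q$. We claim that for non-negative $c_{1},\dots,c_{p}\in\C F$ supported in $B_{q}$,
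\begin{equation}\label{eq:powers}
 \sum_{x\in\Pi}(c_{1}\cdots c_{p})(x)\leq pq\,(p+1)^{4}\,|B_{q}|^{4}\prod_{j}\|\lambda(c_{j})\|.
\end{equation}
Each $x\in\Pi$ that contributes is a reduced word $yu^{d}y^{-1}$ with $2\leq d\leq pq$. The points $y$, $yu$, $yu^{2}$, $yu^{d}$ lie in this order on the geodesic from $e$ to $x$ in the Cayley tree. If $x=z_{1}\cdots z_{p}$ with $z_{j}\in B_{q}$, then the partial products pass within distance $q$ of these points, in this order. Hence
\begin{multline*}
 (c_{1}\cdots c_{p})(x)\leq\sum f_{1}(yb_{1})\,f_{2}(b_{1}^{-1}ub_{2})\,f_{3}(b_{2}^{-1}ub_{3})\\
 \cdot f_{4}(b_{3}^{-1}u^{d-2}b_{4})\,f_{5}(b_{4}^{-1}y^{-1}).
\end{multline*}
The sum runs over $b_{1},\dots,b_{4}\in B_{q}$ and over the ways to cut $c_{1}\cdots c_{p}$ into five consecutive, possibly empty, products $f_{1},\dots,f_{5}$. Bound $f_{4}$ by its supremum, and sum over $y$ and over $u$ using the Cauchy--Schwarz inequality. Since $\|f\|_{\infty}\leq\|f\|_{2}\leq\|\lambda(f)\|$, we obtain \eqref{eq:powers}.

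Fix $m$ and write $p=km+j$ with $0\leq j<m$. Then $|a^{p}|\leq|a^{m}|^{k}|a^{j}|$ pointwise. So \eqref{eq:powers} and the bound on $\theta$ give
\[
 \limsup_{p}|\theta(a^{p})|^{1/p}\leq\|\lambda(|a^{m}|)\|^{1/m}.
\]
Now let $m\to\infty$ and use \eqref{eq:haagerup}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:strong}]
We may assume that $a=a^{*}$ and $\|a\|\leq 1$. Put $R=\|\pi_{T}(a)\|$.

For the upper bound, expand a smooth function $h$ on $[-1,1]$ in Chebyshev polynomials, $h=\sum_{p}h_{p}P_{p}$. We have $\|P_{p}(a)\|\leq 1$, the length of the words in $P_{p}(a)$ grows linearly in $p$, and $|h_{p}|\leq C_{k}p^{-k}\|h\|_{C^{k}}$ for all $k$. By Lemma \ref{lemma:expansion}, the formula $\nu_{a}(h)=\sum_{p}h_{p}\nu(P_{p}(a))$ defines a distribution supported in $[-1,1]$, and
\[
 \Ex\Tr h(\rho_{M}(a))=Mn\,\langle h(\lambda(a))\delta_{e},\delta_{e}\rangle+\nu_{a}(h)+O(1/M).
\]
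The moments of $\nu_{a}$ are the numbers $\nu(a^{p})$. By Lemma \ref{lemma:growth}, the Stieltjes transform of $\nu_{a}$ extends holomorphically to $\{|z|>R\}$. A distribution is the jump of its Stieltjes transform across the real line, so $\nu_{a}$ is supported in $[-R,R]$. Choose $h\geq 0$ equal to $0$ near $[-R,R]$ and to $1$ outside $(-R-\epsilon,R+\epsilon)$. The first two terms on the right hand side vanish. Hence $\|\rho_{M}(a)\|\geq R+\epsilon$ has probability $O(1/M)$.

For the lower bound, let $x\neq e$. By \eqref{eq:trace} with trivial weights, the expected number of fixed points of $x$ in $\{1,\dots,M\}$ is bounded. So the normalised trace of $\rho_{M}(x)$ tends to $0$ in probability. Next, define an isometry $V\colon\C^{n}\to\C^{M}\otimes\C^{n}$ by $V\xi=M^{-1/2}\sum_{m}\delta_{m}\otimes\xi$. Then $V^{*}\rho_{M}(x)V$ is the average over $m$ of the product of the weights on the walk that starts at $m$ and reads $x$. Condition on the permutations. If this walk visits no vertex twice, the product has mean $T_{x}$, and the expected number of other starting points is bounded. Each walk shares an edge with at most $\ell(x)^{2}$ walks, so the conditional variance of the average is $O(1/M)$. Thus $V^{*}\rho_{M}(x)V\to T_{x}$ in probability.

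These two limits of positive definite functions show that, with probability tending to $1$, the number $\|\rho_{M}(a)\|+\epsilon$ exceeds both $\|\lambda(a)\|$ and the norm of $\pi_{T}(a)$ on the invariant subspace generated by $\delta_{e}\otimes\C^{n}$. By part 3 of Lemma \ref{lemma:dilation}, the larger of these two numbers is $R$.
\end{proof}

From now on, $S$ is countably infinite. A monomial representation of $F$ on $\ell^{2}(X)$ has an underlying action on the set $X$. We call a sequence of monomial representations on finite sets $X_{N}$ \emph{eventually free} if each $x\neq e$ has no fixed point in $X_{N}$ for almost all $N$.

\begin{proposition}\label{proposition:models}
For each $N$, let $T^{N}=(T^{N}_{s})_{s\in S}$ be a family of admissible matrices of a common size. There is an eventually free sequence of monomial representations $\rho_{N}$ such that
\[
 \|\rho_{N}(a)\|-\|\pi_{T^{N}}(a)\|\to 0\quad\text{for all } a\in\C F.
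\]
If all $T^{N}_{s}$ are doubly stochastic, the $\rho_{N}$ can be taken to be permutation representations.
\end{proposition}
\begin{proof}
Enumerate the elements of $\C F$ with coefficients in $\mathbb{Q}(i)$ as $a_{1},a_{2},\dots$. Choose increasing subgroups $F_{N}$, generated by finite subsets of $S$, such that $a_{1},\dots,a_{N}\in\C F_{N}$. On $F_{N}$, the representation $\pi_{T^{N}}$ is the sum of its analogue for $F_{N}$ and of copies of the regular representation. So both define the same norm on $\C F_{N}$.

In the Schreier graph of independent uniform permutations, the numbers of cycles of lengths $1,\dots,N$ converge jointly to independent Poisson variables as $M\to\infty$ \cite{djpp}. Hence the probability that there is no such cycle has a positive limit. Together with Theorem \ref{theorem:strong}, this gives a monomial representation $\rho_{N}$ of $F_{N}$ with two properties. No word of length between $1$ and $N$ has a fixed point, and $\|\rho_{N}(a_{j})\|$ is within $1/N$ of $\|\pi_{T^{N}}(a_{j})\|$ for $j\leq N$. Let the remaining generators act trivially. In the doubly stochastic case, choose measures $\mu_{s}$ on the permutation matrices.
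\end{proof}

\section{Application to groupoids}

\begin{theorem}\label{theorem:main}
For each separable $C^{*}$-algebra $A$, there is a minimal, effective, Hausdorff \'etale groupoid $G$ with a twist $\Sigma$ such that $C^{*}_{r}(G,\Sigma)$ is simple, purely infinite and $E$-equivalent to $A$. The twist can be chosen trivial if and only if $A$ is $E$-equivalent to a separable $C^{*}$-algebra with a real form.
\end{theorem}

We divide the proof into four lemmas. The first encodes $A$ in admissible matrices.

\begin{lemma}\label{lemma:admissible}
There are admissible matrices $T^{N}_{s}\in M_{n_{N}}(\C)$, indexed by $N\in\mathbb{N}$ and a countable set $S$, with the following property. Let
\[
 \cT\subseteq\prod_{N}M_{n_{N}}(\C)\Big/\bigoplus_{N}M_{n_{N}}(\C)
\]
be generated by $1$ and the classes $T_{s}$ of the sequences $(T^{N}_{s})_{N}$. Then there is a unital $*$-homomorphism $\varepsilon\colon\cT\to M_{2}(\C)$ such that each $\varepsilon(T_{s})$ is admissible and $\ker\varepsilon\sim A$. If $A$ has a real form, all $T^{N}_{s}$ and $\varepsilon(T_{s})$ can be taken doubly stochastic.
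\end{lemma}
\begin{proof}
The suspension $A'=C_{0}((0,1),A)$ is quasidiagonal \cite{voiculescu}, so there is an embedding $\phi\colon A'\to\prod M_{k_{N}}(\C)/\bigoplus M_{k_{N}}(\C)$. Choose a countable set $X$ of elements of norm at most $1/2$ that generates $A'$. If $A$ has a real form, take $X$ inside the induced real form of $A'$; we call this the real case. Otherwise, arrange that $iX=X$. Lift each $\phi(x)$ to matrices $x_{N}$ of norm at most $1/2$, with $(ix)_{N}=ix_{N}$ in the second case. Regard the $x_{N}$ as operators on the real Hilbert space $H_{N}=\C^{k_{N}}$, equipped with its standard Gaussian measure.

We recall second quantisation \cite[Chapter 4]{janson}. The complex space $L^{2}(H_{N})$ is the sum of the symmetric tensor powers of the complexification of $H_{N}$. A contraction $y$ on $H_{N}$ induces an operator $\Gamma_{k}(y)$ of norm at most $\|y\|^{k}$ on the $k$-th summand, and $\Gamma_{k}(ty)=t^{k}\Gamma_{k}(y)$ for real $t$. The sum $\Gamma(y)=\sum_{k}\Gamma_{k}(y)$ preserves positivity, the constant function $1$ and the integral. It is compact if $\|y\|<1$. The operator $P=\Gamma(0)$ is the projection onto the constants, and $\Gamma_{1}(y)=y\oplus\overline{y}$ if $y$ is complex-linear.

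Denote by $P$, $\Gamma_{k}(x)$ and $\Gamma(tx)$ also the classes of the corresponding sequences in $Q=\prod B(L^{2}(H_{N}))/\bigoplus B(L^{2}(H_{N}))$. Let $D_{k}\subseteq Q$ be generated by all $\Gamma_{k}(x)$ with $x\in X$. The algebras $\C P,D_{1},D_{2},\dots$ are mutually orthogonal. In the real case, $D_{1}\cong A'$, because $x\mapsto\phi(x)\oplus\overline{\phi(x)}$ extends from the real form to an embedding of $A'$. In the other case, $D_{1}=\phi(A')\oplus\overline{\phi(A')}$. So in both cases,
\[
 \bigoplus_{k\geq 1}D_{k}\cong A'\oplus R,
\]
where $R$ is the sum of the $D_{k}$ with $k\geq 2$ and, in the second case, of $\overline{\phi(A')}$.

For $x\in X$ and rational $t\in[0,1]$, consider the operators
\[
 \text{(a)}\ \ \Gamma(tx),\qquad
 \text{(b)}\ \ \tfrac{2}{3}\Gamma(tx/2)+\tfrac{1}{3}\Gamma(-tx),\qquad
 \text{(c)}\ \ \tfrac{1}{2}\Gamma(x)+\tfrac{i}{2}\Gamma(ix),
\]
omitting (c) in the real case. Each of them has the form $V=c_{V}P+V'$ with $|c_{V}|\leq 1$ and $V'\in A'\oplus R$, and $c_{V}=1$ for (a) and (b). The closed span of the values of a power series in $t$ contains its coefficients. Hence the $V'$ of type (a) generate $A'\oplus R$. In type (b), the coefficient of $t^{k}\Gamma_{k}(x)$ is $(2^{1-k}+(-1)^{k})/3$, which vanishes only for $k=1$. In type (c), the component in $D_{1}$ is $0\oplus\overline{\phi(x)}$. Therefore the $V'$ of types (b) and (c) generate $R$.

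Let $S$ be the set of pairs $s=(V,f)$, where $f\colon[0,1]\to[0,1]$ runs through a countable family of continuous functions that contains $0$. This family shall have dense span in $C_{0}((0,1))$ if $V$ is of type (a), and in $C_{0}((0,1])$ otherwise. For $u\in[0,1]$, put
\[
 W_{s}(u)=c_{V}P+f(u)V'=f(u)V+(1-f(u))c_{V}P.
\]
In $C([0,1],Q)$, the functions $W_{s}$ generate $\C P\oplus A_{1}$, where
\[
 A_{1}=C_{0}((0,1),A')\oplus C_{0}((0,1],R).
\]
The first summand is the double suspension of $A$ and the second is a cone. Thus $A_{1}\sim A$.

It remains to discretise. Enumerate the operators $V$ and denote their $N$-th components by $V_{N}$. These are compact. So $H_{N}$ has a partition into finitely many, and at least two, sets of equal measure whose conditional expectation $E_{N}$ satisfies $\|E_{N}V_{N}E_{N}-V_{N}\|<1/N$ for the first $N$ operators $V$. In the basis of normalised indicator functions, each $E_{N}\Gamma(y)E_{N}$ is doubly stochastic. Hence the matrices
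\[
 T^{N}_{s}=\bigoplus_{l=0}^{N}E_{N}W_{s}(l/N)_{N}E_{N}
 \quad\text{on}\quad\bigoplus_{l=0}^{N}E_{N}L^{2}(H_{N})
\]
are admissible, and doubly stochastic in the real case. The functions $u\mapsto W_{s}(u)_{N}$ are equicontinuous as $N$ varies. So every $*$-polynomial without constant term has the same norm in the $T_{s}$ as in the $W_{s}$, and $\cT=\C 1+\C P+A_{1}$.

Restriction to the summand $l=0$ maps $\cT$ onto $C^{*}(1,P)\cong\C^{2}$, with kernel $A_{1}$, and sends $T_{s}$ to $c_{V}P$. Identifying $P$ with the $2\times 2$-matrix all of whose entries are $1/2$, we obtain $\varepsilon$.
\end{proof}

We add two indices $s_{1},s_{2}$ to $S$ and put $T^{N}_{s_{1}}=T^{N}_{s_{2}}=1$. This does not change $\cT$. Let $F$ be free on $S$, and denote by $B_{T}$ the $C^{*}$-algebra generated by $\pi_{T}(F)$.

\begin{lemma}\label{lemma:kernel}
\begin{enumerate}
\item $\|\pi_{T}(a)\|=\limsup_{N}\|\pi_{T^{N}}(a)\|$ for all $a\in\C F$.
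\item The map $\pi_{T}(x)\mapsto\pi_{\varepsilon(T)}(x)$ extends to a surjection $B_{T}\to B_{\varepsilon(T)}$ whose kernel is Morita equivalent to $\ker\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\K=\K(\ell^{2}(F))$ and $\cE(\cT)=C^{*}_{r}(F)\otimes 1+\K\otimes\cT$. This is a split extension of $C^{*}_{r}(F)$ by the essential ideal $\K\otimes\cT$. It is functorial for unital $*$-homomorphisms and contains $B_{T}$ by Lemma \ref{lemma:dilation}.

1. Lifting matrix entries defines a $*$-homomorphism
\[
 \cE(\cT)\to\prod_{N}\cE(M_{n_{N}}(\C))\Big/\bigoplus_{N}\cE(M_{n_{N}}(\C))
\]
that sends $\pi_{T}(a)$ to the class of $(\pi_{T^{N}}(a))_{N}$. It is injective on $\K\otimes\cT$ and therefore isometric.

2. Let $p\in\K\otimes\cT$ be the projection whose only non-zero entry is $1$ at $(e,e)$, and let $h=(s_{1}+s_{1}^{-1}+s_{2}+s_{2}^{-1})/4$. The unitaries $\pi_{T}(s_{1})$ and $\pi_{T}(s_{2})$ fix the range of $p$ pointwise. On its complement, $\pi_{T}(h)$ has norm at most $\|\lambda(h)\|<1$ by part 3 of Lemma \ref{lemma:dilation}. Hence $p=\lim_{k}\pi_{T}(h)^{k}\in B_{T}$. Since the $(e,e)$-entry of $\pi_{T}(s)$ is $T_{s}$, we get $pB_{T}p=p(\K\otimes\cT)p\cong\cT$.

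We claim that $p$ is full in the ideal $I=B_{T}\cap(\K\otimes\cT)$. Let $\varphi$ be an irreducible representation of $B_{T}$ with $\varphi(p)=0$. It is contained in the restriction of an irreducible representation $\psi$ of $\cE(\cT)$. If $\psi$ vanishes on $\K\otimes\cT$, then $\varphi(I)=0$. Otherwise, $\psi\circ\pi_{T}=\pi_{\sigma(T)}$ for a representation $\sigma$ of $\cT$ on some space $H$, and the space of $\varphi$ is orthogonal to $\delta_{e}\otimes H$. By Lemma \ref{lemma:dilation}, $\varphi$ then factors through $B_{T}/I=C^{*}_{r}(F)$. This proves the claim.

The surjection is the restriction of $\cE(\varepsilon)$. Its kernel $J=B_{T}\cap(\K\otimes\ker\varepsilon)$ is an ideal of $I$, so it is Morita equivalent to $pJp\cong\ker\varepsilon$.
\end{proof}

Next, we attach a groupoid to a sequence of representations, modifying a construction of Higson, Lafforgue and Skandalis \cite{hls}; see also \cite{willett}. Let $\mathcal{C}$ be the Cuntz groupoid, which is Hausdorff and \'etale, has compact unit space, and satisfies $C^{*}_{r}(\mathcal{C})=\cO_{2}$.

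\begin{lemma}\label{lemma:groupoid}
Let $(\rho_{N})_{N}$ be an eventually free sequence of monomial representations of $F$ on finite sets $X_{N}$. There is a twisted groupoid $(G,\Sigma)$ with an exact sequence
\[
 0\to\bigoplus_{N}B(\ell^{2}(X_{N}))\otimes\cO_{2}\to C^{*}_{r}(G,\Sigma)\to B\to 0,
\]
where $B$ is the completion of $\C F$ in the norm $\limsup_{N}\|\rho_{N}(a)\|$. A subsequence corresponds to the reduction of $(G,\Sigma)$ to a closed invariant subset. If all $\rho_{N}$ are permutation representations, then $\Sigma$ is trivial.
\end{lemma}
\begin{proof}
Write $\rho_{N}(x)\delta_{j}=c_{N}(x,j)\delta_{xj}$. Let $G_{N}$ be the product of the pair groupoid on $X_{N}$ with $\mathcal{C}$, and let $G=F\sqcup\bigsqcup_{N}G_{N}$. We declare each $G_{N}$ to be open and take the sets
\[
 U_{x,k}=\{x\}\cup\bigcup_{N\geq k}\{(xj,j)\mid j\in X_{N}\}\times\mathcal{C}^{0}
\]
as a neighbourhood base at $x\in F$. They are compact open bisections and satisfy $U_{x,k}U_{y,k}=U_{xy,k}$. So $G$ is \'etale, and $G^{0}$ is the one-point compactification of $\bigsqcup_{N}G_{N}^{0}$. As the sequence is eventually free, $U_{x,k}\cap U_{y,k}=\emptyset$ for $x\neq y$ and large $k$. Thus $G$ is Hausdorff.

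Let $\Sigma=G\times\C$, with the product operations. Let $u_{x}$ be the section over $U_{x,1}$ with value $1$ at $x$ and value $c_{N}(x,j)$ on $\{(xj,j)\}\times\mathcal{C}^{0}$. Give $\Sigma$ the product topology over each $G_{N}$, and require that each $u_{x}$ is a local trivialisation. Since $u_{x}u_{y}=u_{xy}$, this defines a twist, and it is trivial if all $c_{N}$ equal $1$.

The $u_{x}$ and the algebras $C_{c}(G_{N})$ span a dense subalgebra of $C^{*}_{r}(G,\Sigma)$. The units of the $G_{N}$ are dense in $G^{0}$. So restriction embeds $C^{*}_{r}(G,\Sigma)$ into $\prod_{N}B(\ell^{2}(X_{N}))\otimes\cO_{2}$, and it maps $u_{x}$ to $(\rho_{N}(x)\otimes 1)_{N}$. This gives the exact sequence. The assertion on subsequences is clear from the construction.
\end{proof}

The last lemma adapts a construction of Kumjian \cite{kumjian} to groupoids.

\begin{lemma}\label{lemma:simple}
For each non-empty twisted groupoid $(H,\Sigma_{H})$, there is a minimal and effective twisted groupoid $(G,\Sigma)$ such that $C^{*}_{r}(G,\Sigma)$ is simple, purely infinite and $KK$-equivalent to $C^{*}_{r}(H,\Sigma_{H})$. If $\Sigma_{H}$ is trivial, so is $\Sigma$.
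\end{lemma}
\begin{proof}
Put $B=C^{*}_{r}(H,\Sigma_{H})$. Let $\pi\colon B\to B(\ell^{2}(I))$ be the sum of countably infinitely many copies of the regular representations at a countable dense set of units, with the natural basis. Then $\pi$ is faithful and non-degenerate. Sections supported on bisections act as weighted partial permutations, and the diagonal part of $\pi(b)$ is $\pi(b|_{H^{0}})$.

Let $\cO$ be the Toeplitz algebra of the $B$-correspondence $\ell^{2}(I)\otimes B$ with left action $\pi\otimes 1$. By Pimsner's theorems \cite{pimsner}, $\cO$ is universal for representations of this correspondence, and the inclusion $B\to\cO$ is a $KK$-equivalence. Inducing the Fock representation by $\pi$, we represent $\cO$ faithfully on the $\ell^{2}$-space of non-empty finite words over $I$. Here $b\in B$ acts through $\pi$ on the first letter. If $S_{\alpha}$ denotes the isometry that prepends the possibly empty word $\alpha$, then $\cO$ is the closed span of the operators $S_{\alpha}bS_{\beta}^{*}$.

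Let $\mu j$ be a word with last letter $j$, and let $j_{1},j_{2},\dots$ be copies of $j$ in distinct summands of $\pi$. We claim that
\[
 S_{\mu j_{k}}^{*}aS_{\mu j_{k}}\to\langle a\delta_{\mu j},\delta_{\mu j}\rangle 1\quad\text{in norm, for all } a\in\cO.
\]
It suffices to take $a=S_{\alpha}bS_{\beta}^{*}$ and $k$ such that the summand of $j_{k}$ contains no letter of $\alpha\beta\mu$. Both sides vanish unless $\alpha$ and $\beta$ are initial segments of $\mu$. If they are, and their lengths differ, then the right hand side vanishes. So does the left hand side, since $j_{k}$ is compared with a letter from another summand. If $\alpha=\beta$, both sides are the same diagonal entry of $\pi(b)$. This proves the claim.

For positive $a\neq 0$, choose $\mu j$ such that $t=\langle a\delta_{\mu j},\delta_{\mu j}\rangle>0$. For each $c\in\cO$, we have $S_{\mu j_{k}}c\in\cO$ and $(S_{\mu j_{k}}c)^{*}a(S_{\mu j_{k}}c)\to tc^{*}c$. As $\cO\neq\C$, it follows that $\cO$ is simple and purely infinite.

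Let $\Omega$ be the set of infinite words over $I$ that are not eventually periodic. By universality, the same formulas define a representation of $\cO$ on $\ell^{2}(\Omega)$, which is faithful by simplicity. Let $D\subseteq\ell^{\infty}(\Omega)$ be the closed span of the operators $S_{\alpha}fS_{\alpha}^{*}$ with $f\in C_{0}(H^{0})$. By aperiodicity, the diagonal part of $S_{\alpha}bS_{\beta}^{*}$ is $S_{\alpha}(b|_{H^{0}})S_{\alpha}^{*}$ if $\alpha=\beta$, and $0$ otherwise. So $D=\cO\cap\ell^{\infty}(\Omega)$, and taking the diagonal part is a faithful conditional expectation $\Delta\colon\cO\to D$.

Since $D$ separates the points of $\Omega$, it is maximal abelian. An approximate unit of $C_{0}(H^{0})$ is one for $\cO$. If $b$ is supported on a bisection, then $S_{\alpha}bS_{\beta}^{*}$ is a weighted partial permutation and therefore normalises $D$. Thus $D$ is a Cartan subalgebra. Renault's theorem yields $(G,\Sigma)$, and $G$ is minimal because $\cO$ is simple.

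Assume that $\Sigma_{H}$ is trivial. Then the normalisers with non-negative matrix entries form a $*$-semigroup with dense span, so their germs exhaust $G$. If two of them, $m$ and $n$, have the same germ at a unit $u$, then $\Delta(m^{*}n)(u)$ is non-zero and hence positive. So $m$ and $n$ determine the same unit vector in the fibre of $\Sigma$ over this germ. These vectors form a continuous multiplicative section, and $\Sigma$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Choose $T^{N}$ and $\varepsilon$ as above. Apply Proposition \ref{proposition:models} to the sequence $(T^{N})_{N}$ and to the constant sequence $\varepsilon(T)$. By Lemma \ref{lemma:kernel}, we obtain eventually free sequences $(\rho_{N})_{N}$ and $(\rho'_{N})_{N}$ such that
\[
 \limsup_{N}\|\rho_{N}(a)\|=\|\pi_{T}(a)\|\geq\|\pi_{\varepsilon(T)}(a)\|=\lim_{N}\|\rho'_{N}(a)\|.
\]
Let $(K,\Sigma_{K})$ be the twisted groupoid that Lemma \ref{lemma:groupoid} attaches to the sequence $\rho_{1},\rho'_{1},\rho_{2},\rho'_{2},\dots$. Let $(K',\Sigma_{K'})$ be its reduction corresponding to $(\rho'_{N})_{N}$, and let $q$ be the restriction map. We get a commutative diagram with exact rows and surjective vertical maps,
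\[
 \begin{array}{ccccccccc}
 0&\to&I\oplus I'&\to&C^{*}_{r}(K,\Sigma_{K})&\to&B_{T}&\to&0\\
 &&\downarrow&&\downarrow{\scriptstyle q}&&\downarrow&&\\
 0&\to&I'&\to&C^{*}_{r}(K',\Sigma_{K'})&\to&B_{\varepsilon(T)}&\to&0,
 \end{array}
\]
where $I$ and $I'$ are $\cO_{2}$-stable. By the snake lemma, $(\ker q)/I$ is the kernel of the right vertical map. Lemmas \ref{lemma:kernel} and \ref{lemma:admissible} now give $\ker q\sim\ker\varepsilon\sim A$.

The ideal $\ker q$ need not come from an open subgroupoid, but the mapping cone of $q$ is a groupoid $C^{*}$-algebra. Indeed, let
\[
 H=(K\times\{0\})\cup(K'\times[0,1)).
\]
This is the reduction of $K\times[0,1)$ to a closed invariant set, and we equip it with the pull-back $\Sigma_{H}$ of $\Sigma_{K}$. The regular representations of $H$ are those of the slices. Hence restriction embeds $C^{*}_{r}(H,\Sigma_{H})$ into
\[
 Z=\{(b,f)\in C^{*}_{r}(K,\Sigma_{K})\oplus C_{0}([0,1),C^{*}_{r}(K',\Sigma_{K'}))\mid f(0)=q(b)\}.
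\]
The image contains the ideal $C_{0}((0,1),C^{*}_{r}(K',\Sigma_{K'}))$ and maps onto the quotient $C^{*}_{r}(K,\Sigma_{K})$, so it equals $Z$. The quotient of $Z$ by $\ker q$ is a cone. Therefore
\[
 C^{*}_{r}(H,\Sigma_{H})\sim\ker q\sim A,
\]
and Lemma \ref{lemma:simple} gives the first assertion.

If $A$ has a real form, then all matrices above are doubly stochastic, all representations $\rho_{N},\rho'_{N}$ are permutation representations, and all twists are trivial. Conversely, complex conjugation of functions defines a real form of $C^{*}_{r}(G)$.
\end{proof}

\section{Relations to other constructions}

\paragraph{The Hausdorff cover}
For an \'etale groupoid $G$, the cover $\frakH G$ gives a geometric description of the regular representation of Khoshkam and Skandalis \cite{khoshkam} and an inclusion $C^{*}_{r}(G)\subseteq C^{*}_{r}(\frakH G)$; see \cite{timmermann}. In \cite{bghl}, there is an example where no $*$-homomorphism between these algebras is injective on $K$-theory. Theorem \ref{theorem:main} provides a Hausdorff groupoid without this defect, also when $G$ is not \'etale.

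\begin{proposition}
Let $G$ be a groupoid with a Haar system, not necessarily Hausdorff. Then each of $C^{*}_{r}(G)$ and $C^{*}(G)$ is $E$-equivalent to the reduced $C^{*}$-algebra of some minimal, effective, Hausdorff \'etale groupoid.
\end{proposition}
\begin{proof}
Both algebras are separable. Complex conjugation of functions is isometric for both norms and defines real forms.
\end{proof}

Unlike $\frakH G$, the new groupoid depends on choices.

\paragraph{The examples of Higson, Lafforgue and Skandalis}
In \cite{hls}, a Kazhdan-type projection shows that restriction to a closed invariant subset need not give an exact sequence on the $K$-theory of reduced $C^{*}$-algebras. Our projection $p$ plays the same role, and the corner that it cuts out carries the class of $A$. In the groupoid $H$ from the proof of Theorem \ref{theorem:main}, this whole class comes from the failure of exactness. Indeed, the full $C^{*}$-algebra $C^{*}(H,\Sigma_{H})$ is an extension of the cone over $C^{*}(K',\Sigma_{K'})$ by $I$. Thus
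\[
 C^{*}(H,\Sigma_{H})\sim 0,\qquad C^{*}_{r}(H,\Sigma_{H})\sim A.
\]

\paragraph{The universal coefficient theorem}
By results of Tu \cite{tu} and of Barlak and Li \cite{barlak}, a separable nuclear $C^{*}$-algebra with a Cartan subalgebra satisfies the universal coefficient theorem (UCT). For nuclear $A$, we have $E(A,B)=KK(A,B)$ \cite{connes}. So if $C^{*}_{r}(G,\Sigma)$ in Theorem \ref{theorem:main} could be taken nuclear whenever $A$ is, then all separable nuclear $C^{*}$-algebras would satisfy the UCT. Our construction does not give this. We also do not know whether $E$ can be replaced by $KK$ in Theorem \ref{theorem:main}, since we use exactness for an extension that need not be semisplit. The theorem does show that groupoids suffice to test the UCT.

\begin{proposition}
A separable nuclear $C^{*}$-algebra $A$ satisfies the UCT if and only if $KK(A,C^{*}_{r}(G))=0$ for every minimal, effective, Hausdorff \'etale groupoid $G$ with $K_{*}(C^{*}_{r}(G))=0$.
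\end{proposition}
\begin{proof}
The UCT for $A$ is equivalent to $KK(A,B)=0$ for all separable $B$ with $K_{*}(B)=0$ \cite[\S 23.10]{blackadar}. For such $B$, the sum of $B$ and its complex conjugate has a real form and vanishing $K$-theory. It is therefore $E$-equivalent to some $C^{*}_{r}(G)$ as in the statement, and $KK(A,B)$ is a direct summand of $KK(A,C^{*}_{r}(G))$.
\end{proof}

\paragraph{Embeddings and strong convergence}
The closest universality result known to us is due to Nishikawa \cite{nishikawa}, who embeds each separable quasidiagonal $C^{*}$-algebra into the reduced $C^{*}$-algebra of an \'etale groupoid. An embedding alone does not determine the $E$-theory of the larger algebra. For that, one has to identify everything that the groupoid generates besides the given algebra, and this is the purpose of Theorem \ref{theorem:strong}.

For trivial weights, that theorem recovers the strong convergence of random permutations, proved by Bordenave and Collins \cite{bordenave} and again in \cite{cgtv}. Outlying eigenvalues of particular operators on randomly weighted graphs were studied by Stephan and Massouli\'e \cite{stephan}. Here we need the norms of all elements of the group algebra, with matrix weights of arbitrary mean.

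\end{document}
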